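\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\ff}{\mathbf f}
\newcommand{\Af}{{_{\mathcal A}\mathbf f}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\tF}{\widetilde F}
\newcommand{\tE}{\widetilde E}
\newcommand{\tf}{\tilde f}
\newcommand{\te}{\tilde e}
\newcommand{\eps}{\varepsilon}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\HOM}{\mathrm{HOM}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\RHOM}{\mathrm{RHOM}}
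\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Seq}{\mathrm{Seq}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\pmd}{\text{-pmod}}
\newcommand{\lra}{\longrightarrow}

\title{Categorification of quantum groups and canonical bases\\ over an arbitrary ground ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For any symmetrizable Kac--Moody algebra and any commutative ground ring, the homotopy category of graded projective modules over the Khovanov--Lauda--Rouquier rings has a full exceptional collection which lifts the canonical basis. It follows that the categorification theorem of Khovanov and Lauda holds over $\Z$ and extends to all higher $K$-groups. The same is true for cyclotomic quotients.
\end{abstract}

\tableofcontents

\section{Introduction}

Our aim is to free the categorification theorem of Khovanov and Lauda from the assumption that the ground ring is a field, and to extend it from the Grothendieck group to the whole of algebraic $K$-theory.

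Let $\Af$ be Lusztig's integral form of the negative half of a quantum group \cite{Lus}. Khovanov and Lauda \cite{KL1} introduced graded rings $R(\nu)$ and proved that, over a field and in the simply-laced case, the Grothendieck group $K_0(R)$ of graded projective modules over $R=\bigoplus_\nu R(\nu)$ is isomorphic to $\Af$ as a twisted bialgebra. The theorem holds for all symmetrizable Cartan data and all choices of parameters \cite{KL2,Rou1,Rou2}. Its analogue for cyclotomic quotients is due to Kang--Kashiwara \cite{KK} and Webster \cite{Web1}. Surjectivity of $\Af\to K_0(R)$ is proved by classifying simple modules and using the Krull--Schmidt property, and Khovanov and Lauda asked in \cite[Section 3.2]{KL1} whether it remains true over $\Z$.

Varagnolo--Vasserot \cite{VV} and Rouquier \cite{Rou2} showed that indecomposable projectives give the canonical basis when the Cartan matrix is symmetric, the field has characteristic zero, and the parameters come from a quiver. This can fail for other parameters \cite[Section 3.3]{KL1}, \cite{Kas3} and in positive characteristic, already in type $A_5$ \cite{Wil}.

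Finer structure is known in finite type, where $R(\nu)$ is stratified by standard modules \cite{Kato,BKM} and has an affine cellular basis over $\Z$ \cite{KLo}. Over a field, Murata \cite{Mur1} extended the stratification to the part of the module category attached to a Weyl group element, in any type. For general Cartan data, Hu and Shi \cite{HS} determined the degree zero part of the cocenter of a cyclotomic quotient over any field, and Hu, Mathas, Shi and Webster \cite{HMSW} proved an integral generation theorem for Chow groups of cores of quiver varieties. We know of no earlier answer to the question over $\Z$ for a general graph.

Fix a Cartan datum, a commutative ring $\kk$, and parameters $Q_{ij}$ over $\kk$ as in Section~\ref{sec-def}. Let $R(\nu)\pmd$ be the category of finitely generated graded projective modules and degree-preserving maps, and put $K_n(R)=\bigoplus_\nu K_n(R(\nu)\pmd)$.

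\begin{thm}\label{thm-K}
There is an isomorphism of twisted bialgebras over $K_0(\kk)[q,q^{-1}]$,
$$\gamma: K_0(\kk)\otimes_\Z\Af\lra K_0(R),$$
which sends each product $\theta$ of divided powers to the class of the projective module $P_\theta$. For every $n\ge 0$, multiplication by the classes $\gamma(x)$ is an isomorphism
$$K_n(\kk)\otimes_\Z\Af\lra K_n(R).$$
\end{thm}

In particular, $K_0(R)\cong\Af$ over $\Z$. We deduce the theorem from a description of the bounded homotopy category $\cP_\nu$ of $R(\nu)\pmd$. Let $B=\bigsqcup B_\nu$ be the crystal $B(\infty)$, and let $G(b)\in\Af$ be the canonical basis element indexed by $b\in B$.

\begin{thm}\label{thm-exc}
There are complexes $C_b\in\cP_\nu$, $b\in B_\nu$, and a total order on $B_\nu$, with the following properties.
\begin{enumerate}
\item The grading shifts $q^dC_b$, $d\in\Z$, generate $\cP_\nu$ as a thick subcategory.
\item $\RHom(C_b,C_b)=\kk$, and $\RHom(C_b,q^dC_c)=0$ if $d>0$, or if $d=0$ and $b>c$.
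\item The complexes $C_b$ commute with any change of the ground ring.
\item $[C_b]=\gamma(G(b))$.
\end{enumerate}
\end{thm}

Thus the canonical basis is always the basis of a full exceptional collection, with no restriction on the Cartan matrix, the parameters, or the characteristic. The $C_b$ need not be modules (Section~\ref{sec-ex}), so the theorem makes no positivity assertion. Section~\ref{sec-cyc} proves the corresponding results for cyclotomic quotients.

The proof lifts Kashiwara's crystal lattice to the derived category of $R(\nu)$. We define derived versions of the Kashiwara operators at the left and right ends of a diagram, and compare the two ends in an induction modelled on Kashiwara's grand loop \cite{Kas1} and his crystal embedding \cite{Kas2}. The main step is the one-vertex computation in Proposition~\ref{prop-one}. The $C_b$ are then cut out by a truncation in the spirit of Morel's weight truncation \cite{Mor}.

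Several ingredients are borrowed. The string order on words comes from \cite[Section 3.2]{KL1}. The triangle in Lemma~\ref{lem-strata}(c) is a derived form of the exact sequence of Kang and Kashiwara \cite{KK}, and the categories $\ker E_i$ are familiar from work on reflection functors \cite{McN,Mur2}. The extra vertex in Section~\ref{sec-cyc} is Crawley-Boevey's device, used for these rings in \cite{Web2}. Our lift of the crystal differs from those in \cite{LV,Lee}, which are carried by simple or indecomposable objects over a field.

\section{Rings $R(\nu)$ and their derived categories}

\subsection{Definitions}\label{sec-def}

Let $(I,\cdot)$ be a Cartan datum \cite{Lus}. Each weight involves finitely many vertices, so we assume that $I$ is finite. Put $d_i=i\cdot i/2$ and $q_i=q^{d_i}$, and let $[n]_i$ be the quantum integer in $q_i$. Choose polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)\in\kk[u,v]$ with $Q_{ii}=0$. For $i\ne j$ we require that $Q_{ij}$ be homogeneous of degree $-2\,i\cdot j$, where $\deg u=i\cdot i$ and $\deg v=j\cdot j$, and that the coefficient of $u^{-i\cdot j/d_i}$ be a unit.

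For $\nu\in\N[I]$ of height $|\nu|=m$, let $\Seq(\nu)$ be the set of words $w=w_1\dots w_m$ of weight $\nu$. The $\kk$-algebra $R(\nu)$ is generated by orthogonal idempotents $1_w$ with sum $1$, dots $x_1,\dots,x_m$, and crossings $\tau_1,\dots,\tau_{m-1}$. The dots commute with each other and with the $1_w$, distant crossings commute, $\tau_k1_w=1_{s_kw}\tau_k$, and
\begin{align*}
(\tau_kx_l-x_{s_k(l)}\tau_k)1_w&=\delta_{w_k,w_{k+1}}(\delta_{l,k}-\delta_{l,k+1})1_w,\\
\tau_k^21_w&=Q_{w_kw_{k+1}}(x_k,x_{k+1})1_w,\\
(\tau_k\tau_{k+1}\tau_k-\tau_{k+1}\tau_k\tau_{k+1})1_w&=\delta_{w_k,w_{k+2}}
\frac{Q_{w_kw_{k+1}}(x_k,x_{k+1})-Q_{w_kw_{k+1}}(x_{k+2},x_{k+1})}{x_k-x_{k+2}}1_w.
\end{align*}
The degrees of $x_k1_w$ and $\tau_k1_w$ are $w_k\cdot w_k$ and $-w_k\cdot w_{k+1}$. The rings of \cite{KL1} have $Q_{ij}=u+v$ for adjacent vertices and $Q_{ij}=1$ for distinct nonadjacent ones. Over any $\kk$, the products of a reduced crossing diagram (one for each permutation), a monomial in the dots, and an idempotent $1_w$ form a basis \cite[Theorem 3.7]{Rou1}. Let $\psi$ be the anti-involution fixing the generators. Let $\sigma$ be the involution which reflects a diagram from left to right and changes the sign of each crossing of equally labelled strands.

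All modules are graded. We write $qM$ for $M$ with the grading shifted up by one, and $fM$ for the direct sum of shifts given by $f\in\N[q,q^{-1}]$. Put $P_w=R(\nu)1_w$. Let $\cD_\nu$ be the unbounded derived category of graded $R(\nu)$-modules. Its compact objects form the category $\cP_\nu$, and we call them perfect. $\RHom$ refers to degree-preserving maps, and $\RHOM(Z,W)=\bigoplus_d\RHom(q^dZ,W)$.

The category $\cP_\nu$ has the duality $\overline Z=\HOM(Z,R(\nu))^\psi$, which inverts $q$ and fixes each $P_w$. The pairing
$$(Z,W)=Z^\psi\otimes^L_{R(\nu)}W$$
on $\cD_\nu$ is symmetric, and equals $\RHOM(\overline Z,W)$ when $Z$ is perfect.

A \emph{localizing} subcategory is a full triangulated subcategory closed under direct sums; it is then closed under summands. A \emph{lattice} is a localizing subcategory $\cL\subset\cD_\nu$ with $q\cL\subset\cL$. We write $\langle S\rangle$ for the smallest lattice containing $S$. Two objects of $\cL$ are \emph{congruent}, $Z\equiv W$, if they are isomorphic in the Verdier quotient $\cL/q\cL$. In particular, $Z\equiv0$ means $Z\in q\cL$. A triangulated functor which commutes with $q$ and takes one lattice into another preserves congruences.

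We use two standard facts about a localizing subcategory generated by compact objects \cite{Nee}. It has a Bousfield localization which preserves direct sums, and its compact objects form the thick subcategory on the same generators.

\subsection{Induction and restriction}

The nilHecke ring $R(ni)$ is a matrix ring over a polynomial ring $\Sym_n$ with generators in positive degrees. Its column module $P_{i^{(n)}}$ is self-dual, and $R(ni)\cong[n]_i!\,P_{i^{(n)}}$. Writing $\circ$ for the induction product, define
$$F_i^{(n)}Z=P_{i^{(n)}}\circ Z,\qquad F_i^{*(n)}Z=Z\circ P_{i^{(n)}},$$
and let $E_i^{(n)}$ and $E_i^{*(n)}$ be the right adjoints. We omit $(n)$ when $n=1$, so $E_iZ$ is the sum of the $1_wZ$ over words beginning with $i$. These functors are exact and preserve direct sums. The involution $\sigma$ exchanges starred and unstarred functors, so each statement below has a \emph{mirror image}, which we use freely.

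We have $F_iF_i^{(n)}\cong[n+1]_iF_i^{(n+1)}$ and $E_i^n\cong[n]_i!\,E_i^{(n)}$. The remaining facts are cases of the Mackey filtration \cite[Section 2.6]{KL1}, which follows from the basis theorem over any $\kk$; see also \cite[Section 3]{KK}. For all $i,j$, the functor $F_i^{(n)}$ commutes with $F_j^{*(m)}$, and $E_i$ commutes with $E_j^*$. For $i\neq j$,
\begin{equation}\label{eq-ij}
E_iF_j^{*(m)}\cong F_j^{*(m)}E_i,\qquad E_iF_j\cong q^{-i\cdot j}F_jE_i .
\end{equation}
For $Z$ of weight $\nu$ there are natural exact sequences
\begin{gather}
0\lra \kk[x]\otimes Z\lra E_iF_iZ\lra q_i^{-2}F_iE_iZ\lra0,\label{eq-EF}\\
0\lra F_i^*E_iZ\lra E_iF_i^*Z\lra q^{-i\cdot\nu}\,\kk[x]\otimes Z\lra0.\label{eq-EFs}
\end{gather}
In \eqref{eq-EFs} the dot on the removed strand acts on the last term as $x$. By induction on $n$,
\begin{equation}\label{eq-depth}
E_i^nZ=0\quad\text{implies}\quad E_i^{n+1}F_iZ=E_i^{n+1}F_i^*Z=0.
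\end{equation}
Finally, let $V$ be a complex of $R(ni)\otimes R(\nu)$-modules on which $E_i$, applied to the second factor, vanishes. Then the unit of adjunction is an isomorphism
\begin{equation}\label{eq-unit}
V\cong\Res_{ni,\nu}\Ind_{ni,\nu}V.
\end{equation}

\subsection{Results that we quote}\label{sec-quote}

Let $\ff=\Q(q)\otimes\Af$, with generators $\theta_i$. Our $q$ is that of Kashiwara, and is Lusztig's $v^{-1}$.

\medskip\noindent{\bf The theorem over a field} \cite{KL1,KL2,Rou1,Rou2}. If $\kk$ is a field, there is an isomorphism of twisted bialgebras $\gamma:\Af\to K_0(R)$ sending $\theta_{j_1}^{(n_1)}\cdots\theta_{j_r}^{(n_r)}$ to the class of $F_{j_1}^{(n_1)}\cdots F_{j_r}^{(n_r)}\kk$. It takes the bar involution to the duality, and Lusztig's form to the graded Euler characteristic of $(\,,\,)$.

\medskip\noindent{\bf The canonical basis} \cite{Kas1}. The Kashiwara operators $\te_i,\tf_i$ preserve the crystal lattice $L(\infty)\subset\ff$, and $B$ is a basis of $L(\infty)/qL(\infty)$. The element $G(b)$ is the unique element of $\Af\cap L(\infty)\cap\overline{L(\infty)}$ that reduces to $b$.

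\medskip\noindent{\bf The two crystal structures.} Besides $\te_i,\tf_i,\eps_i$, the set $B$ carries the mirror operators $\te_i^*,\tf_i^*,\eps_i^*$. An element $b\ne1$ has $\eps_i(b)>0$ for some $i$ and $\eps_j^*(b)>0$ for some $j$. The following statements are the embedding theorem \cite[Theorem 2.2.1]{Kas2} written out with the tensor product rule; see also \cite[Section 3.2]{KS}.
\begin{enumerate}
\item[(B1)] For $i\neq j$, the operators $\tf_i$ and $\tf_j^*$ commute, $\tf_i$ preserves $\eps_j^*$, and $\tf_j^*$ preserves $\eps_i$.
\item[(B2)] Given $b$ and $i$, there is $c\in B_\mu$ with $\eps_i(c)=\eps_i^*(c)=0$ and $\lambda:=-i\cdot\mu/d_i\ge0$, and there are $N,r,s\geq 0$ with $r+s=\min(N,\lambda)$, such that
$$b=\tf_i^{\,N-r}(\tf_i^*)^{r}c=(\tf_i^*)^{N-s}\tf_i^{\,s}c,\qquad \eps_i(b)=N-r,\qquad\eps_i^*(b)=N-s.$$
\end{enumerate}

\subsection{String filtrations}

Fix $i$. Let $\cD^{\ge n}$ be the localizing subcategory generated by the image of $F_i^n$. It is generated by the shifts of those $P_w$ for which $w$ begins with $i^n$, and its right orthogonal is $\ker E_i^n$. Let $\Gamma_nZ\to Z$ be the universal map from $\cD^{\ge n}$. We obtain a finite filtration of $Z=\Gamma_0Z$, with layers
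$$\gr_nZ=\Cone(\Gamma_{n+1}Z\to\Gamma_nZ)\in\cD^{\ge n}\cap\ker E_i^{n+1}.$$
The $\gr_n$ are triangulated functors that preserve direct sums, and $\gr_m\gr_n=\delta_{mn}\gr_n$. We set $\gr_n=0$ for $n<0$. The functor $\Pi_i=\gr_0$ is the localization onto $\ker E_i$. For $n\ge0$ define the \emph{derived Kashiwara operators}
$$\tF_{i,n}=F_i^{(n)}\Pi_i,\qquad\tE_{i,n}=\Pi_iE_i^{(n)}.$$
Their mirror images are denoted $\Pi_i^*$, $\tF^*_{i,n}$, $\tE^*_{i,n}$. The pairing vanishes between $\cD^{\ge1}$ and $\ker E_i$, so $(\Pi_iZ,W)\cong(\Pi_iZ,\Pi_iW)\cong(Z,\Pi_iW)$. Since $P_{i^{(n)}}$ is self-dual, it follows that
\begin{equation}\label{eq-adj}
(\tF_{i,n}Z,W)\cong(Z,\tE_{i,n}W).
\end{equation}

\begin{lem}\label{lem-comm}
(a) $F_i^{(m)}\gr_n\cong\gr_{n+m}F_i^{(m)}$ and $E_i^{(m)}\gr_{n+m}\cong\gr_{n}E_i^{(m)}$.

(b) For $j\ne i$, each of $F_j^{*(m)}$, $\Pi_j^*$ commutes with each of $F_i^{(n)}$, $\Pi_i$.
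\end{lem}

\begin{proof}
A triangulated functor which takes $\cD^{\ge n}$ to $\cD^{\ge n+k}$ and $\ker E_i^n$ to $\ker E_i^{n+k}$, for all $n$, intertwines $\gr_n$ with $\gr_{n+k}$. By \eqref{eq-EF} and \eqref{eq-depth} this applies to $F_i^{(m)}$ with $k=m$ and to $E_i^{(m)}$ with $k=-m$. It applies with $k=0$ to any sum-preserving functor that commutes with $F_i$ and $E_i$. Hence $F_j^{*(m)}$ and $E_j^*$ commute with $\Pi_i$, by \eqref{eq-ij} and its mirror image. Reflecting, $\Pi_j^*$ commutes with $F_i^{(n)}$ and $E_i$, and therefore with $\Pi_i$.
\end{proof}

\begin{lem}\label{lem-strata}
Let $Z\in\cD_\nu$.

(a) $\tE_{i,m}\tF_{i,n}Z$ is $\Sym_n\otimes\Pi_iZ$ if $m=n$, and is zero otherwise.

(b) $\gr_nZ\in\langle\tF_{i,n}\tE_{i,n}Z\rangle$.

(c) If $E_iZ=0$, there is a distinguished triangle $q^{-i\cdot\nu}F_iZ\to F_i^*Z\to\Pi_iF_i^*Z$.

(d) $\Pi_i$ preserves perfect complexes.
\end{lem}

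\begin{proof}
(a) By Lemma~\ref{lem-comm}, $\tE_{i,m}=E_i^{(m)}\gr_m$ and $\tF_{i,n}=\gr_nF_i^{(n)}$. This settles $m\neq n$, and the case $m=n$ follows from \eqref{eq-unit}.

(b) Put $W=\gr_nZ$ and $V=E_i^{(n)}W=\tE_{i,n}Z$. Then $E_iV=0$, and by Morita equivalence $\Res_{ni,\nu-ni}W\cong P_{i^{(n)}}\otimes_{\Sym_n}V$. The Koszul resolution of the bimodule $\Sym_n$ is finite and involves only nonnegative shifts of $\Sym_n\otimes\Sym_n$. Hence $\Ind\,\Res\,W$ belongs to $\langle F_i^{(n)}V\rangle\subset\cD^{\ge n}$. By \eqref{eq-unit}, the counit $\Ind\,\Res\,W\to W$ becomes an isomorphism after restriction. Its cone lies in $\cD^{\ge n}\cap\ker E_i^n=0$.

(c) We have $E_i^2F_i^*Z=0$, so $\Gamma_1F_i^*Z=\gr_1F_i^*Z$. By the proof of (b), this is $\Ind_{i,\nu}\Res_{i,\nu}F_i^*Z$, which is $q^{-i\cdot\nu}F_iZ$ by \eqref{eq-EFs}.

(d) We show that $\Pi_iP_w$ is perfect by induction on the length of $w$. The functor $F_j^*$ preserves $\cD^{\ge1}$, so $\Pi_iP_{wj}=\Pi_iF_j^*\Pi_iP_w$. For $j\ne i$ this is $F_j^*\Pi_iP_w$. For $j=i$ it is the cone of a map from a shift of $F_i\Pi_iP_w$ to $F_i^*\Pi_iP_w$, by (c).
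\end{proof}

\section{A crystal lattice in the derived category}

\subsection{A computation at one vertex}

In this subsection we fix $i$, drop it from the notation, and put $t=q_i$. Let $\mu\in\N[I]$ satisfy $\lambda=-i\cdot\mu/d_i\ge0$.

\begin{lem}\label{lem-van}
An $R(\mu+(\lambda+1)i)$-module annihilated by $E^*$ and $E^{\lambda+2}$ is annihilated by $E^{\lambda+1}$.
\end{lem}

\begin{proof}
Let $S$ be the quotient of $R(\mu+(\lambda+1)i)$ by all $1_w$ such that $w$ ends with $i$ or begins with $i^{\lambda+2}$. We must show that $1_wS=0$ when $w$ begins with $i^{\lambda+1}$. Each graded piece of $1_wS$ is a finitely generated $\kk$-module whose formation commutes with base change. So we may assume that $\kk$ is a field.

By the theorem over a field, $\theta_{w_1}\cdots\theta_{w_m}\mapsto\mathrm{gdim}\,1_wS$ defines a $\Q(q)$-linear map from $\ff_{\mu+(\lambda+1)i}$ to $\Q((q))$. It vanishes on $\ff\theta_i+\theta_i^{\lambda+2}\ff$. The quotient $\ff/\ff\theta_i$ of the Verma module of highest weight zero is integrable over $U_t(\mathfrak{sl}_2)$, and $\theta_i$ acts by left multiplication as the lowering operator. The image of $\ff_\mu$ has weight $\lambda$. It is spanned by multiples of $\theta_i$ and by highest weight vectors, and the latter are killed by $\theta_i^{\lambda+1}$. Therefore $\theta_i^{\lambda+1}\ff_\mu\subset\ff\theta_i+\theta_i^{\lambda+2}\ff$.
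\end{proof}

Let $Y\in\cD_\mu$ satisfy $EY=E^*Y=0$. For $0\le r,s\le N$ put
$$L_{N,r}=F^{(N-r)}\Pi F^{*(r)}Y=\tF_{N-r}\tF_r^*Y,\qquad M_{N,s}=F^{*(N-s)}\Pi^*F^{(s)}Y=\tF^*_{N-s}\tF_sY.$$
Note that $\gr_{N-r}L_{N,r}=L_{N,r}$. Write $v_s=\Pi^*F^{(s)}Y$. Since $\Pi^*F\Pi^*=\Pi^*F$, the mirror image of Lemma~\ref{lem-strata}(c) gives a triangle
\begin{equation}\label{eq-v}
t^{\lambda-2s}F^*v_s\lra Fv_s\lra[s+1]v_{s+1}.
\end{equation}
By \eqref{eq-depth} and induction, $E^{s+1}v_s=0$, and hence $E^{N+1}M_{N,s}=0$. Applying Lemma~\ref{lem-van} to the cohomology of $v=v_{\lambda+1}$ gives $E^{\lambda+1}v=0$. Then $\Hom(v,v)=\Hom(F^{(\lambda+1)}Y,v)=0$, so $v=0$. By \eqref{eq-v} and symmetry, $M_{N,s}=0$ for $s>\lambda$ and $L_{N,r}=0$ for $r>\lambda$.

Applying $F^{*(N-s)}$ to \eqref{eq-v}, and then reflecting, we get triangles
\begin{gather}
t^{\lambda-2s}[N-s+1]M_{N+1,s}\lra FM_{N,s}\lra[s+1]M_{N+1,s+1},\label{eq-M}\\
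t^{\lambda-2r}[N-r+1]L_{N+1,r}\lra F^*L_{N,r}\lra[r+1]L_{N+1,r+1}.\label{eq-L}
\end{gather}

\begin{prop}\label{prop-one}
Let $0\le r\le N$ and $0\le s\le\min(N,\lambda)$. Then $\gr_{N-r}M_{N,s}$ lies in the lattice $\langle L_{N,r}\rangle$. In this lattice it is congruent to $L_{N,r}$ if $r+s=\min(N,\lambda)$, and to zero otherwise.

Consequently, all $M_{N,s}$ lie in $\langle L_{N,0},\dots,L_{N,N}\rangle$, and there $M_{N,s}\equiv L_{N,r}$ whenever $r+s=\min(N,\lambda)$.
\end{prop}

\begin{proof}
The second assertion follows from the first because $E^{N+1}M_{N,s}=0$. We prove the first by induction on $N$, starting from $M_{0,0}=L_{0,0}=Y$. Assume it for $N$. Fix $0\le r\le N+1$, and put
$$\cJ=\langle L_{N+1,r}\rangle,\qquad W_s=\gr_{N+1-r}M_{N+1,s},\qquad H_s=t^{N-r}F\,\gr_{N-r}M_{N,s}.$$
All congruences are taken in $\cJ$. Let $\{k\}=t^{k-1}[k]=1+t^2+\dots+t^{2k-2}$. If $k\geq1$ and $\{k\}W\in\cJ$, then $W\in\cJ$ and $W\equiv\{k\}W$.

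For $r\le N$ we have $t^{N-r}FL_{N,r}=\{N-r+1\}L_{N+1,r}$, while for $r=N+1$ we have $H_s=0$. So the inductive hypothesis shows that $H_s\in\cJ$ and
\begin{equation}\label{eq-H}
H_s\equiv\begin{cases}L_{N+1,r}&\text{if }r+s=\min(N,\lambda),\\0&\text{otherwise.}\end{cases}
\end{equation}
Apply $t^{N-r}\gr_{N+1-r}$ to \eqref{eq-M}. By Lemma~\ref{lem-comm}(a), for $0\le s\le\min(N,\lambda)$ we get a triangle
\begin{equation}\label{eq-three}
t^{\lambda-r-s}\{N-s+1\}W_s\lra H_s\lra t^{N-r-s}\{s+1\}W_{s+1}.
\end{equation}
There are three cases.

\emph{Case 1: $r+s<\min(N+1,\lambda)$.} The object $M_{N+1,s}$ is a summand of $t^{N-s}F^*M_{N,s}$, and $M_{N,s}$ lies in the lattice generated by the $L_{N,r'}$. By \eqref{eq-L}, $\gr_{N+1-r}F^*L_{N,r'}$ lies in $t^{\lambda-r-N}\cJ$ if $r'=r$, lies in $t^{1-r}\cJ$ if $r'=r-1$, and is zero otherwise. Therefore
$$W_s\in t^{\min(\lambda,N+1)-r-s}\cJ\subset q\cJ.$$

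\emph{Case 2: $N\ge\lambda$ and $r+s\ge\lambda$.} Use descending induction on $s$, starting from $W_{\lambda+1}=0$. Shift \eqref{eq-three} to read
$$\{N-s+1\}W_s\lra t^{r+s-\lambda}H_s\lra t^{N-\lambda}\{s+1\}W_{s+1}.$$
The middle term lies in $\cJ$. The last term lies in $q\cJ$, because $r+s+1>\lambda$. Hence $W_s\in\cJ$ and $W_s\equiv t^{r+s-\lambda}H_s$. By \eqref{eq-H} this is congruent to $L_{N+1,r}$ if $r+s=\lambda$, and to zero if $r+s>\lambda$.

\emph{Case 3: $N<\lambda$ and $r+s\ge N+1$.} Use ascending induction on $s$. If $s=0$, then $r=N+1$ and $W_0=\Pi F^{*(N+1)}Y=L_{N+1,N+1}$. If $s>0$, take \eqref{eq-three} for $s-1$ and shift it to read
$$t^{\lambda-N}\{N-s+2\}W_{s-1}\lra t^{r+s-N-1}H_{s-1}\lra\{s\}W_s.$$
We know that $W_{s-1}\in\cJ$, by Case 1 or by induction. Since $\lambda>N$, the first term lies in $q\cJ$. Hence $W_s\in\cJ$ and $W_s\equiv t^{r+s-N-1}H_{s-1}$. By \eqref{eq-H} this is congruent to $L_{N+1,r}$ if $r+s=N+1$, and to zero if $r+s>N+1$.
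\end{proof}

\subsection{The grand loop}

Define lattices $\cL_\nu\subset\cD_\nu$ recursively. Put $\cL_0=\langle\kk\rangle$; its objects have no cohomology in negative internal degrees. For $\nu\ne0$, let $\cL_\nu$ be generated by $\tF_{i,n}\cL_{\nu-ni}$ and $\tF^*_{i,n}\cL_{\nu-ni}$, over all $i\in I$ and $n\ge1$. From now on congruences are taken in these lattices.

\begin{thm}\label{thm-loop}
There are objects $X_b\in\cL_\nu$, $b\in B_\nu$, with $X_1=\kk$, such that the following statements and their mirror images hold.
\begin{enumerate}
\item[(a)] For $k$ large, $q^k\cL_\nu\subset\langle R(\nu)\rangle$ and $q^kR(\nu)\in\cL_\nu$.
\item[(b)] $\cL_\nu$ is generated by $q\cL_\nu$ and the $X_b$.
\item[(c)] For all $i$ and $n\ge0$, the functors $\tF_{i,n}$ and $\tE_{i,n}$ preserve the lattices, and
$$\tF_{i,n}X_b\equiv\begin{cases}X_{\tf_i^nb}&\text{if }\eps_i(b)=0,\\0&\text{otherwise,}\end{cases}\qquad
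\tE_{i,n}X_b\equiv\begin{cases}X_{\te_i^nb}&\text{if }\eps_i(b)=n,\\0&\text{otherwise.}\end{cases}$$
\end{enumerate}
\end{thm}

We first record a consequence that is needed inside the induction. Let $S$ be a set of functors of the form $E_i$ or $E_i^*$, and let $\Pi_S$ be the localization onto the intersection of their kernels.

\begin{lem}\label{lem-S}
Suppose that (c) holds for all $\Pi_i$ and $\Pi_i^*$ on $\cD_\mu$, and let $Z\in\cL_\mu$ be congruent to $X_b$. If the numbers $\eps_i(b)$, $\eps_i^*(b)$ attached to the members of $S$ all vanish, then the cone of $Z\to\Pi_SZ$ lies in $q\cL_\mu$. Otherwise $\Pi_SZ\in q\cL_\mu$.
\end{lem}

\begin{proof}
If $\eps_i(b)=0$, then $Z\equiv\Pi_iZ$. The functor $\Gamma_1$ preserves $\cL_\mu$, so $\Gamma_1Z\equiv\Gamma_1\Pi_iZ=0$. Thus the natural map $Z\to\Pi_iZ$ has its cone in $q\cL_\mu$. If $\eps_i(b)>0$, then $\Pi_iZ\in q\cL_\mu$.

Form $Z=Z_0\to Z_1\to\cdots$ by applying the projectors attached to $S$ in cyclic order. Each member of $S$ kills infinitely many $Z_k$, and hence kills the homotopy colimit $Z_\infty$. The cone of $Z\to Z_\infty$ lies in every localizing subcategory that contains the cones of all $Z_k\to Z_{k+1}$. This shows that $Z_\infty=\Pi_SZ$, and proves the first assertion. In the other case, $Z_k\in q\cL_\mu$ for all large $k$.
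\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-loop}]
The case of weight zero is clear. Let $\nu\neq0$. Assume (a) and (b) in heights less than $|\nu|$, and (c) for functors whose source and target both have height less than $|\nu|$.

\emph{Step 1: proof of (a).} The lattice $\cL_{\nu-ni}$ is contained in a shift of $\langle R(\nu-ni)\rangle$. The complex $\tF_{i,n}R(\nu-ni)$ is perfect by Lemma~\ref{lem-strata}(d), so it lies in a shift of $\langle R(\nu)\rangle$. Together with the mirror image, this gives the first inclusion.

For $Z\in\cL_{\nu-i}$, Lemma~\ref{lem-strata}(b) gives
$$F_i\gr_nZ\in\langle[n+1]_i\tF_{i,n+1}\tE_{i,n}Z\rangle\subset q_i^{-n}\cL_\nu.$$
So $F_i\cL_{\nu-i}\subset q_i^{-|\nu|}\cL_\nu$. The second inclusion follows, since $R(\nu)=\bigoplus_iF_iR(\nu-i)$.

\emph{Step 2: definition of $X_b$.} Let $b\in B_\nu$. When $n=\eps_i(b)>0$, respectively $m=\eps_j^*(b)>0$, put
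$$\ell_i(b)=\tF_{i,n}X_{\te_i^nb},\qquad\rho_j(b)=\tF^*_{j,m}X_{(\te_j^*)^mb}.$$
We claim that $\ell_i(b)\equiv\rho_j(b)$ whenever both are defined.

If $i\ne j$, put $b_0=\te_i^n(\te_j^*)^mb$. By (B1), the inductive hypothesis, and Lemma~\ref{lem-comm}(b),
$$\ell_i(b)\equiv\tF_{i,n}\tF^*_{j,m}X_{b_0}\cong\tF^*_{j,m}\tF_{i,n}X_{b_0}\equiv\rho_j(b).$$

For the case $i=j$, suppose more generally that $\eps_i(b)+\eps_i^*(b)>0$, and take $c,\mu,N,r,s$ as in (B2). Then $N\ge1$. Lemma~\ref{lem-S} with $S=\{E_i,E_i^*\}$ provides $Y\in\cL_\mu$ with $Y\equiv X_c$ and $E_iY=E_i^*Y=0$. Form the objects $L_{N,r'}$ and $M_{N,s'}$ from this $Y$.

For $r',s'<N$ these objects lie in $\cL_\nu$, by the inductive hypothesis and the definition of $\cL_\nu$. The layers of $M_{N,0}$ are $L_{N,N}$ and, by Proposition~\ref{prop-one}, objects of $\langle L_{N,r'}\rangle$ with $r'<N$. So $L_{N,N}\in\cL_\nu$ as well. Proposition~\ref{prop-one} now gives
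\begin{equation}\label{eq-LM}
L_{N,r}\equiv M_{N,s}\quad\text{in }\cL_\nu.
\end{equation}
By the inductive hypothesis, $L_{N,r}\equiv\ell_i(b)$ if $r<N$, and $M_{N,s}\equiv\rho_i(b)$ if $s<N$. This proves the claim.

At least one $\ell_i(b)$ and at least one $\rho_j(b)$ are defined, so all of these objects are congruent. Let $X_b$ be any one of them. If $b'\in B_{\nu-ni}$, $n\geq1$, has $\eps_i(b')>0$, then $\tF_{i,n}X_{b'}=\tF_{i,n}\Pi_iX_{b'}\equiv0$. This proves (c) for $\tF_{i,n}$ and $\tF^*_{i,n}$ with $n\ge1$ and target $\nu$. Statement (b) now follows from (b) in lower heights.

\emph{Step 3: the functors $\tE_{i,n}$ with $n\ge1$.} Fix $i$. For each $b\in B_\nu$ we choose $X_b'\equiv X_b$ as follows. If $\eps_i(b)>0$, take $X'_b=\ell_i(b)$. If $\eps_i(b)=0$, choose $j$ with $m=\eps_j^*(b)>0$. For $j\ne i$ take $X'_b=\tF^*_{j,m}\Pi_iX_{(\te_j^*)^mb}$, which is congruent to $\rho_j(b)$ by (B1). For $j=i$ we have $r=N$ and $s=0$ in (B2), and we take $X'_b=L_{N,N}$, using \eqref{eq-LM}. Both choices are killed by $E_i$. Thus in every case
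\begin{equation}\label{eq-rep}
\gr_{\eps_i(b)}X_b'=X_b'.
\end{equation}
By Lemma~\ref{lem-strata}(a), $\tE_{i,n}X'_b=0$ unless $n=\eps_i(b)$. In that case it is $\Sym_n\otimes\Pi_iX_{\te_i^nb}$, which lies in $\cL_{\nu-ni}$ and is congruent to $X_{\te_i^nb}$.

It remains to show that $\tE_{i,n}\cL_\nu\subset\cL_{\nu-ni}$. By the basis theorem, $E_i^{(n)}R(\nu)$ is a summand of a direct sum of shifts $q^dR(\nu-ni)$ with $d$ bounded below. By (a), and since $\Pi_i$ preserves $\cL_{\nu-ni}$, there is $k$ with $\tE_{i,n}(q^k\cL_\nu)\subset\cL_{\nu-ni}$. Iterating (b), we see that $\cL_\nu$ is generated by $q^k\cL_\nu$ and the $X'_b$. This gives the inclusion, and with it the formula for $\tE_{i,n}X_b$.

\emph{Step 4: the functor $\Pi_i=\tF_{i,0}=\tE_{i,0}$.} For $Z\in\cL_\nu$ and $n\ge1$ we have $\gr_nZ\in\cL_\nu$, by Lemma~\ref{lem-strata}(b) and Step 3. Hence $\Pi_iZ\in\cL_\nu$. By \eqref{eq-rep}, $\Pi_iX_b\equiv\Pi_iX'_b$ is congruent to $X_b$ if $\eps_i(b)=0$, and to zero otherwise.

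The mirror images of Steps 3 and 4 complete the induction.
\end{proof}

\section{Exceptional complexes and the $K$-theory of $R$}

\subsection{Construction of the complexes $C_b$}

Choose a sequence $i_1,i_2,\dots$ in which each vertex occurs infinitely often. Write a word as $w=i_1^{a_1}i_2^{a_2}\cdots$, taking each $a_k\ge0$ in turn as large as possible. Order $\Seq(\nu)$ lexicographically by these exponents. Any word that begins with $i_1^{a_1}\cdots i_{k-1}^{a_{k-1}}i_k^{a_k+1}$ is then greater than $w$.

For $b\in B_\nu$, set $a_1=\eps_{i_1}(b)$, $a_2=\eps_{i_2}(\te_{i_1}^{a_1}b)$, and so on. These are the exponents of the word $w(b)=i_1^{a_1}i_2^{a_2}\cdots$, because the letter following the block $i_k^{a_k}$ cannot be $i_k$. The map $b\mapsto w(b)$ is injective, and we use it to order $B_\nu$.

Let $\cP_{\ge w}$ and $\cP_{>w}$ be the thick subcategories of $\cP_\nu$ generated by all shifts of the $P_{w'}$ with $w'\ge w$ and $w'>w$ respectively. Both are stable under duality. For a word $w$ with exponents $a_k$, put
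$$P_{(w)}=F_{i_1}^{(a_1)}F_{i_2}^{(a_2)}\cdots\kk,\qquad\Theta_w=\tF_{i_1,a_1}\tF_{i_2,a_2}\cdots\kk.$$
The module $P_{(w)}$ is self-dual, and $P_w$ is a sum of its shifts. The complex $\Theta_w$ is perfect by Lemma~\ref{lem-strata}(d).

\begin{lem}\label{lem-theta}
(a) There are maps $\overline\Theta_w\to P_{(w)}\to\Theta_w$ with cones in $\cP_{>w}$.

(b) $\Theta_w\in\cL_\nu$. It is congruent to $X_b$ if $w=w(b)$, and to zero if $w$ is not of this form.

(c) $\RHom(\overline\Theta_w,Z)=0$ for $Z\in q\cL_\nu$. For $Z\equiv X_b$, the complex $\RHom(\overline\Theta_w,Z)$ is isomorphic to $\kk$ if $w=w(b)$, and is zero otherwise.
\end{lem}

\begin{proof}
(a) Pass from $P_{(w)}$ to $\Theta_w$ by inserting the functors $\Pi_{i_k}$ one at a time, from the right. The cone of the map that inserts $\Pi_{i_k}$ lies in the localizing subcategory generated by the image of $F_{i_1}^{a_1}\cdots F_{i_{k-1}}^{a_{k-1}}F_{i_k}^{a_k+1}$. It is perfect, so it lies in $\cP_{>w}$. The other map is obtained by duality.

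(b) This follows from Theorem~\ref{thm-loop}(c).

(c) By \eqref{eq-adj}, $\RHOM(\overline\Theta_w,Z)=(\Theta_w,Z)=\cdots\tE_{i_2,a_2}\tE_{i_1,a_1}Z$. Apply Theorem~\ref{thm-loop}(c) and take the part of internal degree zero.
\end{proof}

Let $\cM$ be the thick subcategory generated by the $q^d\Theta_w$ with $d\ge0$, and let $\overline\cM$ be its image under duality. Define $\cM_{\ge w}$, $\cM_{>w}$ and their duals in the same way, using only the indicated words. Then $\cM\subset\cL_\nu$, and Lemma~\ref{lem-theta}(c) gives
\begin{equation}\label{eq-orth}
\RHom(\overline\cM,q\cL_\nu)=0.
\end{equation}
Let $TZ\to Z$ be the universal map from the localizing subcategory generated by $\overline\cM$, and let $T'Z$ be its cone. The triangulated functor $T$ is the identity on $\overline\cM$ and vanishes on $q\cL_\nu$. In particular, it takes congruent objects to isomorphic ones.

\begin{lem}\label{lem-trunc}
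If $Z\in\cP_{\ge w}$, then $TZ\in\overline\cM_{\ge w}$ and $T'Z\in q\cM_{\ge w}$.
\end{lem}

\begin{proof}
The objects for which the conclusion holds form a thick subcategory. It contains $q^d\Theta_w$ for $d>0$ and $q^d\overline\Theta_w$ for $d\le0$. By descending induction on $w$, it contains $\cP_{>w}$. By Lemma~\ref{lem-theta}(a), it then contains $q^dP_{(w)}$ for every $d$.
\end{proof}

Define
$$C_b=T\Theta_{w(b)}\cong TX_b.$$
By Lemma~\ref{lem-trunc}, $C_b\in\cM\cap\overline\cM$ and $C_b\equiv X_b$. Maps out of an object left orthogonal to $q\cL_\nu$ are unchanged on passing to $\cL_\nu/q\cL_\nu$. So $C_b$ is the only such object congruent to $X_b$, and it does not depend on the sequence $i_1,i_2,\dots$.

\begin{proof}[Proof of Theorem~\ref{thm-exc}(1)--(3)]
Apply $T$ to the map $\overline\Theta_w\to\Theta_w$ of Lemma~\ref{lem-theta}(a). By Lemma~\ref{lem-trunc} we obtain a map
\begin{equation}\label{eq-tri}
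\overline\Theta_w\lra T\Theta_w\quad\text{with cone in }\overline\cM_{>w}\subset\cP_{>w}.
\end{equation}
Thus $\cP_{\ge w}$ is generated by $\cP_{>w}$ and the shifts of $T\Theta_w$. By Lemma~\ref{lem-theta}(b), $T\Theta_w$ is $C_b$ if $w=w(b)$, and is zero if $w$ is not of this form. Descending induction on $w$ proves (1).

For $d>0$, the vanishing in (2) follows from \eqref{eq-orth}. Lemma~\ref{lem-theta}(c) gives
$$\RHom(\overline\cM_{>w(c)},C_c)=0.$$
Since $C_b\in\overline\cM_{\ge w(b)}$, we get $\RHom(C_b,C_c)=0$ for $b>c$. Using \eqref{eq-tri}, we also get $\RHom(C_c,C_c)\cong\RHom(\overline\Theta_{w(c)},C_c)\cong\kk$. A $\kk$-algebra that is free of rank one is spanned by its unit, so this proves (2).

Derived base change along $\kk\to\kk'$ commutes with $F_i^{(n)}$, with $E_i$, and with duality. It therefore commutes with $\Pi_i$, and preserves $\Theta_w$, $\cM$ and $\overline\cM$. The triangle $C_b\to\Theta_{w(b)}\to T'\Theta_{w(b)}$ is characterized by having its outer terms in $\overline\cM$ and $q\cM$. This proves (3).
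\end{proof}

\subsection{The homomorphism $\gamma$ and the canonical basis}

By (2), each functor $-\otimes_\kk q^dC_b$ embeds the perfect complexes of $\kk$-modules in $\cP_\nu$, and the images are semiorthogonal. Finitely many of these images generate a triangulated subcategory that is idempotent complete, and hence thick. By (1), $\cP_\nu$ is the union of such subcategories. Algebraic $K$-theory of $R(\nu)\pmd$ can be computed from bounded complexes, is additive for semiorthogonal decompositions, and commutes with filtered unions \cite[Section 1]{TT}. Therefore
\begin{equation}\label{eq-Kn}
K_n(R(\nu)\pmd)=\bigoplus_{b\in B_\nu,\ d\in\Z}K_n(\kk)\cdot q^d[C_b].
\end{equation}

The external products $C_b\boxtimes C_c$ satisfy (1) and (2) over $R(\nu)\otimes R(\nu')$, with the lexicographic order. Indeed, $\RHOM$ between two of them is a tensor product of two complexes with no cohomology in negative internal degrees, so its degree zero part is the tensor product of their degree zero parts. Hence
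\begin{equation}\label{eq-Kun}
K_0(R(\nu)\otimes R(\nu'))\cong K_0(R(\nu))\otimes_{K_0(\kk)[q,q^{-1}]}K_0(R(\nu')).
\end{equation}
Restriction preserves finitely generated projectives, so it defines a comultiplication on $K_0(R)$.

\begin{prop}\label{prop-can}
If $\kk$ is a field, then $[C_b]=\gamma(G(b))$.
\end{prop}

\begin{proof}
Identify $K_0(R)$ with $\Af$. The class $[\Pi_iP_w]$ is orthogonal to $\theta_i\ff$. By the proof of Lemma~\ref{lem-strata}(d), it differs from $[P_w]$ by an element of $\theta_i\ff$. So $\Pi_i$ induces the orthogonal projection with kernel $\theta_i\ff$, which is $1-\tf_i\te_i$, and $\tF_{i,n}$ induces $\tf_i^n(1-\tf_i\te_i)$. It follows that $[\Theta_{w(b)}]$ lies in $L(\infty)$ and reduces to $b$. In particular, these classes form a basis of $L(\infty)$ over the local ring at $q=0$.

By Lemma~\ref{lem-theta}, the Gram matrix of this basis is the identity modulo $q\Z[[q]]$. So an element of $\ff_\nu$ lies in $L(\infty)$ exactly when it pairs into $\Q[[q]]$ with every $[\Theta_{w(b)}]$. By Lemma~\ref{lem-theta}(c), this holds for the class of every object of $\cM$. Since $C_b\in\cM\cap\overline\cM$ and $T'\Theta_{w(b)}\in q\cM$, the class $[C_b]$ lies in $\Af\cap L(\infty)\cap\overline{L(\infty)}$ and reduces to $b$.
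\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-K} and Theorem~\ref{thm-exc}(4)]
Let $\mathbb A$ be the polynomial ring over $\Z$ on the coefficients of the $Q_{ij}$, with the required coefficients inverted. It is obtained from $\Z$ by polynomial and Laurent polynomial extensions, so $K_0(\mathbb A)=\Z$. Let $\mathbb F$ be its field of fractions.

By \eqref{eq-Kn} and Theorem~\ref{thm-exc}(3), base change $K_0(R_{\mathbb A})\to K_0(R_{\mathbb F})$ takes a basis to a basis. It respects induction, restriction, \eqref{eq-Kun}, and the modules $P_\theta$. The theorem over a field and Proposition~\ref{prop-can} therefore give an isomorphism of twisted bialgebras $\Af\cong K_0(R_{\mathbb A})$ with $\theta\mapsto[P_\theta]$ and $G(b)\mapsto[C_b]$.

The parameters over $\kk$ define a homomorphism $\mathbb A\to\kk$. Base change along it, extended $K_0(\kk)$-linearly, gives a homomorphism of twisted bialgebras $\gamma$ with $\gamma(\theta)=[P_\theta]$ and $\gamma(G(b))=[C_b]$. The $G(b)$ form a basis of $\Af$, so all the maps in Theorem~\ref{thm-K} are isomorphisms by \eqref{eq-Kn}.
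\end{proof}

\begin{rem}
Formula \eqref{eq-Kn} holds for any additive invariant of dg categories that commutes with filtered colimits. For example, the Hochschild homology over $\kk$ of the category $R\pmd$ is $\kk\otimes_\Z\Af$, concentrated in homological degree zero.
\end{rem}

\subsection{An example}\label{sec-ex}

Let $I=\{i,j\}$ with $i\cdot i=j\cdot j=2$, $i\cdot j=-2$, and $Q_{ij}=u^2+\kappa uv+v^2$. The dependence of indecomposable projectives on $\kappa$ was observed in \cite{Kas3}. We have
\begin{align*}
\tF_{j,1}P_{ij}&=\Cone\big((q+q^3)P_{j^{(2)}i}\to P_{jij}\big),\\
\tF_{i,1}P_{jij}&=\Cone\big((1+2q^2+q^4)P_{i^{(2)}j^{(2)}}\to P_{ijij}\big).
\end{align*}
The modules $P_{ij}$, $P_{j^{(2)}i}$ and $P_{i^{(2)}j^{(2)}}$ are obtained from $\kk$ by derived Kashiwara operators. Hence $P_{jij}$ and $P_{ijij}$ lie in the lattices too. A self-dual perfect object of $\cL_\nu$ lies in $\cM\cap\overline\cM$, by Lemma~\ref{lem-trunc}. So for $b=\tf_i\tf_j\tf_i\tf_j1$,
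$$C_b=\Cone\big(\beta:P_{i^{(2)}j^{(2)}}\to P_{ijij}\big),$$
where $\beta$ crosses the two middle strands.

The module of degree zero maps in the opposite direction is spanned by $\overline\beta$. Up to sign, $\overline\beta\beta$ is the result of applying the divided differences in $x_1,x_2$ and in $x_3,x_4$ to $Q_{ij}(x_2,x_3)$, which is $\pm\kappa$. So $C_b$ is isomorphic to a projective module exactly when $\kappa$ is a unit. For $Q_{ij}=(u-v)^2$ over $\Z$, the differential $\beta$ does not split.

\subsection{Cyclotomic quotients}\label{sec-cyc}

Let $\Lambda=(\Lambda_i)\in\N^I$. Let $R^\Lambda(\nu)$ be the quotient of $R(\nu)$ by the elements $x_m^{\Lambda_{w_m}}1_w$, where $m=|\nu|$. This is the image under $\sigma$ of the quotient in \cite[Section 3.4]{KL1}. It is a finitely generated $\kk$-module \cite[Section 4.1]{KK}. For $C\in\cP_\nu$ put $C^\Lambda=R^\Lambda(\nu)\otimes_{R(\nu)}C$.

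Let ${}_{\mathcal A}V(\Lambda)=\Af\,v_\Lambda$ be the integral form of the irreducible module of highest weight $\Lambda$. The nonzero vectors $G(b)v_\Lambda$ form its canonical basis \cite{Kas1}. Over a field, the map $K_0(R)\to K_0(R^\Lambda)$ is identified with $x\mapsto xv_\Lambda$ \cite{KK,Web1}.

\begin{thm}\label{thm-cyc}
If $G(b)v_\Lambda=0$, then $C_b^\Lambda=0$. The remaining $C_b^\Lambda$ satisfy (1) and (2) of Theorem~\ref{thm-exc} in the bounded homotopy category of $R^\Lambda(\nu)\pmd$. For all $n\geq0$, the isomorphism of Theorem~\ref{thm-K} descends to an isomorphism
$$K_n(\kk)\otimes_\Z{}_{\mathcal A}V(\Lambda)\cong K_n(R^\Lambda),$$
under which $[C_b^\Lambda]$ corresponds to $G(b)v_\Lambda$.
\end{thm}

Adjoin a vertex $o$ with $o\cdot o=2$ and $i\cdot o=-d_i\Lambda_i$. Put $Q_{io}(u,y)=u^{\Lambda_i}+y^{d_i\Lambda_i}$ if $\Lambda_i>0$, and $Q_{io}=1$ otherwise. Theorem~\ref{thm-loop} applies to the enlarged datum, and nothing changes in weights $\nu\in\N[I]$.

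Let $y\in R(\nu+o)$ be the dot on the strand labelled $o$; it is central. Let $J\subset R(\nu+o)$ be the ideal generated by the $1_w$ with $w$ ending in a vertex of $I$. Put $S=\{E_i^*:i\in I\}$, and for $Z\in\cD_\nu$ put
$$\Phi Z=Z\circ\big(R(o)/(y)\big)=\Cone(y:q^2F_o^*Z\to F_o^*Z).$$

\begin{lem}\label{lem-frame}
For $C\in\cP_\nu$, the functor $E_o^*$ takes the map $\Phi C\to\Pi_S\Phi C$ to the natural map $C\to C^\Lambda$.
\end{lem}

\begin{proof}
Let $e$ be the sum of the idempotents ending in $o$, so that $eR(\nu+o)e=R(\nu)\otimes\kk[y]$. By the basis theorem, the ideal $eJe$ of this ring is generated by the elements
$$\tau_m\cdots\tau_k\tau_k\cdots\tau_m1_{wo}=\prod_{a=k}^mQ_{w_ao}(x_a,y)1_{wo},\qquad1\le k\le m=|\nu|.$$
Each is a multiple of the one with $k=m$. Hence $R(\nu+o)/(J,y)\cong R^\Lambda(\nu)$, and $E_o^*(\Phi P/J\Phi P)=P^\Lambda$ for a projective module $P$.

It now suffices to show that $\Pi_S\Phi P_w$ is concentrated in homological degree zero. The universal property then identifies it with $\Phi P_w/J\Phi P_w$, and the statement for bounded complexes follows term by term.

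Use induction on the length of the word, the empty word being clear. Suppose that $M=\Pi_S\Phi P_w$ is a module; it is killed by $J$ and $y$. Since $F_i$ commutes with $\Phi$ and with every $F_j^*$, we have $\Pi_S\Phi P_{iw}=\Pi_SF_iM$. The mirror image of Lemma~\ref{lem-strata}(c) presents $\Pi_i^*F_iM$ as the cone of a map of modules
$$\varphi:q^dF_i^*M\lra F_iM$$
for some $d$. For $j\in I\setminus\{i\}$, both modules are killed by $E_j^*$, by the mirror image of \eqref{eq-ij}. So this cone is $\Pi_SF_iM$, and $\ker\varphi$ is killed by $J$ and $y$.

Let $p$ be the sum of the dots on all strands labelled $i$. It is central of positive degree. It acts nilpotently on $\ker\varphi$, since $R^\Lambda$ is finitely generated over $\kk$ in each weight. On the other hand, $F_i^*M$ is a finite direct sum of copies of $M\otimes\kk[x]$, on each of which $p$ acts as $p\otimes1+1\otimes x$. This operator is injective, so $\ker\varphi=0$.
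\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cyc}]
Let $B^\Lambda$ be the set of $b\in B$ with $\eps_i^*(\tf_o^*b)=0$ for all $i\in I$. On $\cD_\nu$ we have $F_o^*=\tF^*_{o,1}$, so $\Phi C_b\equiv X_{\tf_o^*b}$. On $\cD_{\nu+o}$ we have $E_o^*=\tE^*_{o,1}$, which preserves the lattices. Lemmas~\ref{lem-S} and \ref{lem-frame} show that the cone of $C_b\to C_b^\Lambda$ lies in $q\cL_\nu$ if $b\in B^\Lambda$, and that $C_b^\Lambda\in q\cL_\nu$ otherwise. Moreover,
$$\RHom_{R^\Lambda(\nu)}(C_b^\Lambda,q^dC_c^\Lambda)=\RHom_{R(\nu)}(C_b,q^dC_c^\Lambda).$$
For $d\ge0$, by \eqref{eq-orth}, this equals $\RHom(C_b,q^dC_c)$ if $c\in B^\Lambda$, and vanishes otherwise. So $C_c^\Lambda=0$ for $c\notin B^\Lambda$, and the remaining complexes satisfy (2). They satisfy (1) because $R^\Lambda(\nu)$ is the image of $R(\nu)$. Hence \eqref{eq-Kn} holds for $R^\Lambda(\nu)$, with $b$ running over $B^\Lambda\cap B_\nu$.

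The set $B^\Lambda$ does not depend on the ground ring or the parameters. Over a field, the kernel of $K_0(R)\to K_0(R^\Lambda)$ is the kernel of $x\mapsto xv_\Lambda$. Therefore $B^\Lambda=\{b:G(b)v_\Lambda\ne0\}$, and the theorem follows.
\end{proof}

\end{document}
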